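\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gmot}{\mathscr{G}^{\mathrm{mot}}}
\newcommand{\pimot}{\pi_1^{\mathrm{mot}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Geo}{\mathrm{Loc}_{\mathrm{geo}}}
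\newcommand{\NM}{\mathrm{NM}}
\newcommand{\DA}{\mathrm{DA}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\Cmot}{C_{\mathrm{mot}}}
\newcommand{\Ctop}{C_{\mathrm{top}}}
\newcommand{\Csing}{C_{\mathrm{sing}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Function Fields, Anabelian Geometry,\\ and the Motivic Galois Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all isomorphisms between the motivic fundamental groups of function fields
of dimension at least two over algebraically closed fields of characteristic zero:
each one comes from a unique isomorphism of fields
and a unique isomorphism of fibre functors on Nori motives.
It follows that the motivic Galois group of $\Q$ is the full outer automorphism group
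of a single geometric fundamental group.
This is a motivic counterpart of the Bogomolov--Pop theorem.
Ayoub's anabelian presentation of the motivic Galois group, by contrast,
takes as input the fundamental groups of all varieties and all the maps between them.

The main step is to show that specialization of local systems along divisors
is encoded in the abstract group.
This has a second application:
on the generic point of a surface over $\bar\Q$,
every tensor autoequivalence of the category of all complex local systems
preserves those of geometric origin.
\end{abstract}

\tableofcontents

\section{Introduction}
In one sentence, this paper shows that
the motivic Galois group is the group of outer automorphisms of one fundamental group.
We begin by making this precise.

Let $k$ be an algebraically closed subfield of $\CC$, and $X$ a smooth connected $k$-variety.
The subquotients of Betti realizations of Nori motivic local systems on $X$
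are said to be \emph{of geometric origin}.
They form a Tannakian category $\Geo(X)$,
whose dual is the \emph{motivic fundamental group} $\pimot(X,x)$.
Jacobsen \cite{Jac} proved that $\Geo(X)$ is stable under extension,
and that $\pimot(X,x)$ is the kernel of the map from the motivic Galois group of $X$ to that of $k$.
We will be concerned with the generic point of $X$.

\begin{defn}
A \emph{function field} is a subfield $K\subset\CC$ which is finitely generated and transcendental
over an algebraically closed subfield $k$.
The field $k$ is determined by $K$, and the transcendence degree of $K/k$ is the \emph{dimension} of $K$.
We set $\pimot(K):=\lim_U\pimot(U,\eta)$,
where $U$ runs through the dense open subsets of a smooth model of $K$,
and $\eta\in U(\CC)$ is the point given by $K\subset\CC$.
\end{defn}

Write $\NM(K)$ for the category of Nori motives over $K$,
$\omega_K$ for its Betti fibre functor, and $\Gmot(K)$ for the motivic Galois group.
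In the limit, Jacobsen's theorem gives an exact sequence
\begin{equation}\label{eq:fund}
1\to\pimot(K)\to\Gmot(K)\to\Gmot(k)\to1.
\end{equation}

Fix an algebraically closed field of coefficients $\Lambda$ of characteristic zero.
An abstract isomorphism of function fields $\tau\colon K\to K'$
induces a tensor equivalence $\tau_*\colon\NM(K)\to\NM(K')$.
By a \emph{motivic path} over $\tau$ we mean a tensor isomorphism
$h\colon\omega_K\otimes\Lambda\to(\omega_{K'}\circ\tau_*)\otimes\Lambda$.
The pair $(\tau,h)$ identifies the sequences \eqref{eq:fund} for $K$ and $K'$ over $\Lambda$.
Our main result says that there are no other ways of identifying the two kernels.

\begin{thm}[Section~\ref{sec:proof-main}]\label{thm:main}
Let $K$ and $K'$ be function fields of dimension at least two.
Every isomorphism of affine $\Lambda$-group schemes
\[
\pimot(K)_\Lambda\xrightarrow{\ \sim\ }\pimot(K')_\Lambda
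\]
is induced by a unique pair $(\tau,h)$,
where $\tau\colon K\to K'$ is an isomorphism of fields and $h$ is a motivic path over $\tau$.
\end{thm}

The groups carry no further structure here:
we do not prescribe inertia subgroups, weights, Hodge structures or Galois actions.
The theorem is false in dimension one (Rmk.~\ref{rmk:curves}).

In Section~\ref{sec:intro-out} we draw the consequences for the motivic Galois group,
and Section~\ref{sec:intro-other} lists two further applications.
Earlier work is discussed in Section~\ref{sec:background}.
We then state the key technical result (Section~\ref{sec:intro-spec})
and outline the proofs (Section~\ref{sec:intro-sketch}).

\subsection{Outer automorphisms}\label{sec:intro-out}
For an affine $\Lambda$-group scheme $\Pi$,
let $\Out(\Pi)$ be the group of its automorphisms modulo conjugation by $\Pi(\Lambda)$.

\begin{thm}[Section~\ref{sec:proof-cor}]\label{thm:out}\
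\begin{enumerate}
\item For every function field $K$ of dimension at least two, there is an exact sequence
\[
1\to\Gmot(k)(\Lambda)\to\Out\bigl(\pimot(K)_\Lambda\bigr)\to\Aut(K)\to1.
\]
\item Let $X$ be a geometrically integral $\Q$-variety of dimension at least two,
with no non-trivial birational automorphisms over $\bar\Q$. Then
\[
\Gmot(\Q)(\Lambda)\simeq\Out\bigl(\pimot(\bar\Q(X))_\Lambda\bigr).
\]
\end{enumerate}
\end{thm}

In the second part, the embedding of $\bar\Q(X)$ in $\CC$ is arbitrary.
One may take for $X$ the product of two curves of different genera,
neither of which has non-trivial automorphisms over $\bar\Q$.

\subsection{Other results}\label{sec:intro-other}
\subsubsection{Geometric origin}
Let $\Loc(K)$ be the category of all $\Lambda$-local systems at the generic point,
that is, the colimit of the categories $\Loc(U)$.
Its definition does not involve motives.

\begin{thm}[Section~\ref{sec:proof-cor}]\label{thm:geo}
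Let $K$ be a function field of dimension two,
and let $\alpha$ be a $\Lambda$-linear tensor autoequivalence of $\Loc(K)$.
Assume either that $k=\bar\Q$ and $\Lambda=\CC$,
or that $\alpha$ is tensor isomorphic to the identity on local systems with finite monodromy.
Then $\alpha$ preserves local systems of geometric origin.
\end{thm}

\subsubsection{Equivalences of categories of motives}
\begin{thm}[Section~\ref{sec:proof-cor}]\label{thm:nm}
Let $K/k$ and $K'/k'$ be function fields of dimension at least two.
A $\Lambda$-linear tensor equivalence $\NM(K)_\Lambda\to\NM(K')_\Lambda$
which carries $\NM(k)_\Lambda$ onto $\NM(k')_\Lambda$
is isomorphic to $\tau_*$ for a unique isomorphism $\tau\colon K\to K'$.
\end{thm}

This may be compared with the theorem of Jacobsen and Terenzi \cite{JT}
that the whole six functor formalism of Nori motives has no non-trivial $t$-exact autoequivalences.

\subsection{Background}\label{sec:background}
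Ihara asked, and Oda and Matsumoto conjectured,
that $\Gal(\bar\Q/\Q)$ is the automorphism group of the functor
sending a $\Q$-variety to its geometric \'etale fundamental group.
This was proved by Pop; see \cite{Pop19}.
The motivic analogue is due to Ayoub \cite{Ayo}:
the motivic Galois group is the automorphism group of the functor $X\mapsto\pimot(X)$.
This is the closest precursor of our result.
In it, an automorphism comes with a component for every variety, of every dimension,
and these components are assumed to be compatible with all morphisms.

On the profinite side there is a much more rigid statement, going back to Bogomolov \cite{Bog}.
A function field of dimension at least two over an algebraically closed field
is determined, together with its automorphisms, by its absolute Galois group,
and even by a small pro-$\ell$ quotient of it.
For results over $\bar{\mathbb F}_p$ and $\bar\Q$ see \cite{Pop12,Sil};
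the general case is the subject of the recent preprint \cite{OAI}.
Function fields have also been reconstructed from Milnor $K$-theory \cite{BT,CP},
and from Betti cohomology with its mixed Hodge structure \cite{Top}.

Theorem~\ref{thm:main} is to Ayoub's theorem
what the Bogomolov--Pop theorem is to the Ihara--Oda--Matsumoto conjecture.
The group of components of $\pimot(K)$ is $\Gal(\bar K/K)$,
so the existence of $\tau$ can be obtained from the profinite theory
(we give a short direct argument, based on \cite{CP}).
The new content concerns the automorphisms which are trivial on components.
These cannot be detected by finite covers, and we prove that all of them are motivic.
We work throughout with field-valued points of Nori's group,
and say nothing about its derived enhancement.

\subsection{The specialization theorem}\label{sec:intro-spec}
Let $D$ be a prime divisor on a model of $K$.
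For a local system $V$ at the generic point,
the invariants of the local monodromy around $D$ form a local system $\Psi_D(V)$ at the generic point of $D$.

\begin{thm}[Specialization theorem, Thm.~\ref{thm:spec}]
Let $K$ have dimension two.
Consider an automorphism of $\pimot(K)_\Lambda$ which is the identity on the group of components,
and let $\alpha$ be the induced autoequivalence of its category of representations.
For every $D$, $\alpha$ induces an autoequivalence of the corresponding category for $k(D)$,
and there is a monoidal isomorphism $\alpha\circ\Psi_D\simeq\Psi_D\circ\alpha$.
\end{thm}

This takes the place of the local theory in birational anabelian geometry.
The proof does not use the theory of commuting pairs.

\subsection{A sketch of the proofs}\label{sec:intro-sketch}
As in Bogomolov's programme, cup products detect the subfields $F\subset K$ of dimension one.
From these we recover the Kummer classes, and then the field (Section~\ref{sec:field}).

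For the specialization theorem, we regard $K$ as the function field of a curve over $F$.
The first homology and cohomology of this curve, with coefficients in $V$, are group-theoretic.
The intersection form maps one to the other, and its kernel consists of the loops around the punctures.
(That such a form remembers the boundary of a surface is familiar in topology, cf.\ \cite{MT}.)
The form itself is not determined by the fundamental group of the fibre.
The point is that it is invariant under the monodromy of the base,
and this forces any form obtained from it by an automorphism to kill the same loops.
We prove this by tensoring with Kummer extensions (Section~\ref{sec:spec}).

Specializing twice gives an action on paths in curves.
Every homotopy between such paths takes place inside a surface,
so the action extends to paths in all varieties (Section~\ref{sec:paths}).
We are then in a situation close to Ayoub's.
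We use Artin neighbourhoods to turn the action on paths into an element of the motivic Galois group
(Section~\ref{sec:motives}).
This element is unique, by an adaptation of Nori's method for constructible sheaves on affine space
(Section~\ref{sec:faithful}).
Fields of higher dimension are handled by induction.
At almost every stage, we build new local systems as extensions of old ones,
and Jacobsen's theorem guarantees that they are again of geometric origin.

\part{Generic fundamental groups}

\section{Preliminaries}
Unless we say otherwise, varieties are smooth, connected and quasi-projective over $k$,
and \emph{point} means $k$-point.
Paths, cohomology and local systems refer to the analytic topology.
From now on, local systems have coefficients in $\Lambda$,
and we use the same symbol for a motivic local system and for its realization.

\subsection{Motivic input}
We use the following results.
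\begin{enumerate}[(M1)]
\item Nori motivic sheaves have six operations, and perverse and ordinary $t$-structures,
compatibly with the Betti realization.
The Betti realization of the category $\DA_{\mathrm{ct}}$ of constructible Voevodsky motives
factors through them, compatibly with the six operations \cite{IM,Ter,Tub,JT}.
For a field $K\subset\CC$, the category $\NM(K)$ is the universal abelian category
through which Betti $H^0$ on $\DA_{\mathrm{ct}}(K)$ factors by a faithful exact functor.
Each of its objects is a subquotient of some $H^0(A)$.
\item The category $\Geo(X)$ is stable under extension,
and $\pimot(X,x)$ is the kernel of the surjection
from the Tannaka dual of motivic local systems on $X$ to $\Gmot(k)$.
For a motivic local system $M$,
the isomorphism $H^1(\pimot(X,x),M)\simeq H^1(X,M)$ is $\Gmot(k)$-equivariant.
If $M$ is semisimple, so is its realization \cite[\S\S6.1, 7.2]{Jac}.
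\item For a function field $K$, the category $\NM(K)$ is the colimit of the categories of motivic local systems
on the dense open subsets of a model, and it does not depend on the embedding of $K$ in $\CC$
(\cite[\S6]{IM}, see also \cite{Ter26}).
For $K_1/K$ algebraic, $\Gmot(K_1)$ is the preimage of $\Gal(\bar K/K_1)$
under the surjection $\Gmot(K)\to\Gal(\bar K/K)$ \cite[\S9.1]{HMS}.
\item Every torsor under an affine $\Lambda$-group scheme has a $\Lambda$-point \cite{Wib}.
Hence surjections of such groups are surjective on $\Lambda$-points,
and any two $\Lambda$-valued fibre functors are isomorphic.
\end{enumerate}
Stability under extension amounts to an isomorphism on $H^1$, so it passes from $\Q$ to $\Lambda$.
By (M2), a simple object of $\Geo(X)$ is a direct summand of the realization of a motivic local system.
By d\'evissage and (M1), geometric origin is then preserved
by higher direct images along the fibrations considered below,
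and by the functors $\Psi_D$.

\medskip
\emph{In Sections 2 to 6, the symbol $\cL$ stands for either $\Geo$ or $\Loc$.}
We put $\cL(K)=\colim_U\cL(U)$ and write $\Pi_K$ for its Tannaka dual at $\eta$.
In the first case, $\Pi_K=\pimot(K)_\Lambda$.
In both cases $\pi_0(\Pi_K)=\Gal(\bar K/K)$, by the Riemann existence theorem,
and the open subgroups of finite index in $\Pi_K$ are the groups $\Pi_{K_1}$ with $K_1/K$ finite.

A \emph{divisor} of $K$ is a prime divisor $D$ on some model, identified with its valuation $v_D$.
The functor $\Psi_D\colon\cL(K)\to\cL(k(D))$ is left exact and lax monoidal,
and the maps $\Psi_DV\otimes\Psi_DW\to\Psi_D(V\otimes W)$ are injective.
The object $V$ is unramified along $D$ if and only if $\Psi_DV$ has the same rank as $V$.

\subsection{Artin neighbourhoods}
An \emph{elementary fibration} is the complement of a non-empty finite \'etale divisor
in a smooth projective family of connected curves.
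A \emph{tower} is a composition of elementary fibrations,
and an \emph{Artin neighbourhood} is a tower over a point.
Artin neighbourhoods are aspherical,
and they form a basis of the Zariski topology of any smooth variety \cite[Exp.~XI]{SGA4}.
The next lemma is proved by the effacement method of \cite{Bei}; compare also \cite{Ayo}.

\begin{lem}\label{lem:good}
Let $f\colon Z\to B$ be a tower over an Artin neighbourhood.
The functors $R^if_*$ are the derived functors of $f_*\colon\operatorname{Ind}\cL(Z)\to\operatorname{Ind}\cL(B)$.
\end{lem}
\begin{proof}
We show by induction on $\dim Z$ that $R^if_*$ kills injectives for $i>0$.
Let $p\colon Z\to Z'$ be the top fibration of the tower.
Since $p_*$ preserves injectives, it is enough to show that $R^1p_*$ is effaceable.

Take $V\in\cL(Z)$ and put $T=R^1p_*V$.
The obstruction to lifting $\mathrm{id}_T$ to $H^1(Z,p^*T^\vee\otimes V)$ lies in $H^2(Z',T^\vee\otimes p_*V)$.
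By induction, it is killed by some embedding $p_*V\hookrightarrow W$ in $\cL(Z')$.
Let $V_1$ be the pushout of $V$ along $p^*p_*V\to p^*W$.
The map $T\to R^1p_*V_1$ is then the connecting map of an extension $0\to V_1\to V_2\to p^*T\to0$,
and $V_2$ lies in $\cL(Z)$ by (M2).
The embedding $V\to V_2$ induces zero on $R^1p_*$.
\end{proof}

In particular, $H^i(\Pi_K,V)$ agrees with $H^i(K,V):=\colim_UH^i(U,V)$.
Note that the transition maps are injective for $i=1$.

\subsection{Kummer classes}
A function $u\in K^\times$ has a class $[u]\in H^1(K,\Q)$.
We write $0\to\Lambda\to E_u\to\Lambda\to0$ for the corresponding extension.
If $V$ and $c\in H^i(K,V)$ are defined at the generic point of a divisor $D$, then
\begin{equation}\label{eq:res}
\res_D(c\cup[u])=\pm\,v_D(u)\cdot c|_D.
\end{equation}
We also use the $\ell$-adic Kummer class $[u]_\ell\in H^1(\Gal(\bar K/K),\Z_\ell)$.

\begin{lem}\label{lem:kummer-rigid}
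Let $\sigma,\sigma'\colon K\to K'$ be embeddings of function fields which map $k$ onto $k'$.
Suppose that there is a scalar $r$ with $[\sigma x]=r[\sigma'x]$ for all $x\in K^\times$,
or the same for $\ell$-adic classes.
Then $\sigma=\sigma'$.
\end{lem}
\begin{proof}
Let $x\notin k$.
Taking residues, the divisor of $\sigma(x-c)$ is $r$ times that of $\sigma'(x-c)$.
For general $c\in k$, the moving parts of both divisors are reduced and effective, so $r=1$.
Thus $\sigma x=e(x)\,\sigma'x$ with $e(x)\in k'$.
The equation $e(x)\,\sigma'x+1=e(x+1)(\sigma'x+1)$ gives $e(x)=1$.
Finally, $K$ is generated by $K\smallsetminus k$.
\end{proof}

\section{Recovering the field}\label{sec:field}
In this section, $K$ and $K'$ have dimension at least two,
$a\colon\Pi_K\to\Pi_{K'}$ is an isomorphism,
and $\alpha\colon\cL(K)\to\cL(K')$ is the equivalence given by transport of structure.
We also write $\alpha$ for the induced maps on cohomology.

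\begin{prop}\label{prop:field}
There are an isomorphism $\bar\tau\colon\bar K\to\bar K'$ with $\bar\tau(K)=K'$, and a scalar $\lambda\in\Lambda^\times$,
such that $\pi_0(a)$ is conjugation by $\bar\tau$,
and $\alpha[u]=\lambda[\bar\tau u]$ for all $u\in\bar K^\times$.
\end{prop}

\subsection{Curve subfields}
A \emph{curve subfield} of $K$ is a subfield $F$ of dimension one over $k$ which is algebraically closed in $K$.
It corresponds to a rational map $p$ to a curve, with connected general fibre.
A divisor is \emph{horizontal} if it dominates that curve, and \emph{vertical} otherwise.
The functor $p^*$ identifies $\cL(F)$ with a Tannakian subcategory of $\cL(K)$.

\begin{lem}\label{lem:isotropic}
The maximal infinite-dimensional subspaces of $H^1(K,\Lambda)$ on which the cup product vanishes
are exactly the spaces $H^1(F,\Lambda)$, for $F$ a curve subfield.
\end{lem}
\begin{proof}
Let $W$ be an infinite-dimensional subspace on which the cup product vanishes.
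On a fixed model, the set $\mathcal D$ of divisors along which some element of $W$ has a non-zero residue is infinite.
Let $c\in W$ be non-zero and defined on $U$.
Taking residues of cup products, we find that $c|_D=0$ for every $D\in\mathcal D$ which meets $U$.

The classes in $H^1(U,\Q)$ which vanish on all these divisors form a non-zero mixed Hodge substructure.
By \cite[\S10]{Del}, it is the pullback of $H^1(J,\Q)$
along a map $q\colon U\to J$ to a quotient of the semi-abelian Albanese variety.
The map $q$ is not constant, and it contracts each of our divisors to a point.
A morphism whose image has dimension at least two contracts only finitely many divisors to points.
So the image of $q$ is a curve,
and $c\in H^1(F,\Lambda)$ for a curve subfield $F$ for which almost all $D\in\mathcal D$ are vertical.

Two distinct curve subfields have only finitely many vertical divisors in common on a given model.
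Hence $F$ does not depend on $c$, and $W\subseteq H^1(F,\Lambda)$.
For the same reason, there are no inclusions between the spaces $H^1(F,\Lambda)$.
Each of them is infinite-dimensional, and $H^2(F,\Lambda)=0$.
\end{proof}

We obtain a bijection $F\mapsto F'$ between curve subfields, with $\alpha H^1(F,\Lambda)=H^1(F',\Lambda)$.

\begin{lem}\label{lem:subcat}
We have $\alpha\,\cL(F)=\cL(F')$.
\end{lem}
\begin{proof}
A class $c\in H^1(K,V)$ comes from $H^1(F,p_*V)$ if and only if $c\cup H^1(F,\Lambda)=0$.
Indeed, $H^2(F,-)=0$, which gives one direction.
For the other, \eqref{eq:res} shows that $c$ vanishes on a general fibre of $p$,
and we apply the Leray spectral sequence.

The map $H^1(F,p_*V)\to H^1(K,V)$ is injective, and its source is non-zero whenever $p_*V$ is.
So a simple object $V$ lies in $\cL(F)$ if and only if
some non-zero class in $H^1(K,V)$ is killed by $H^1(F,\Lambda)$.
An extension of two objects of $\cL(F)$ lies in $\cL(F)$ if and only if its class is killed by $H^1(F,\Lambda)$.
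Both conditions are respected by $\alpha$, and we conclude by induction on the length.
\end{proof}

\subsection{Proof of Prop.~\ref{prop:field}}
\emph{Step 1: Kummer classes.}
Let $x,y\in K$ be algebraically independent over $k$,
and let $F_1,F_2,F_3$ be the curve subfields containing $x$, $y$ and $xy$.
We claim that the kernel of
\begin{equation}\label{eq:web}
H^1(F_1,\Q)\oplus H^1(F_2,\Q)\oplus H^1(F_3,\Q)\to H^1(K,\Q)
\end{equation}
is spanned by $([x],[y],-[xy])$.
With complex coefficients, $H^1$ is functorially the direct sum
of the logarithmic $1$-forms and the conjugates of the everywhere regular $1$-forms.
A relation
\[
f_1\,d\log x+f_2\,d\log y+f_3\,d\log(xy)=0
\]
between forms from the three curves forces $f_1=f_2=-f_3$, so the $f_i$ are constant.
This proves the claim.

The analogous kernel for $F_1',F_2',F_3'$ is therefore a mixed Hodge structure of dimension one.
It must have type $(1,1)$, so by Abel's theorem it consists of rational multiples of Kummer classes.
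Thus $\alpha[x]$ and $\alpha[y]$ lie in $\lambda\cdot(K'^\times\otimes\Q)$ for one and the same $\lambda\in\Lambda^\times$.
Any two non-constant functions are independent of a common third one,
so the class of $\lambda$ modulo $\Q^\times$ does not depend on $x$ and $y$.
Applying the same argument to $a^{-1}$, we get an isomorphism
\[
\varphi\colon(K^\times/k^\times)\otimes\Q\to(K'^\times/k'^\times)\otimes\Q,
\qquad\alpha[x]=\lambda[\varphi x],
\]
which matches $F^\times\otimes\Q$ with $F'^\times\otimes\Q$ for all curve subfields $F$.

\emph{Step 2: integrality.}
The groups $K^\times/k^\times$ and $K'^\times/k'^\times$ are free abelian.
Rescale $\varphi$ so that it sends one primitive element to a primitive element.

Consider the $\ell$-adic version of \eqref{eq:web} for the fields $F_i'$.
A general fibre of one of the three fibrations is horizontal for the other two.
Hence each component of an element of the kernel is ramified at only finitely many points,
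and the kernel is contained in the $\Q_\ell$-span of the Betti kernel.
By Lemma~\ref{lem:subcat}, $\pi_0(a)$ maps $([x]_\ell,[y]_\ell,-[xy]_\ell)$ into this kernel.
As in Step~1, it follows that $\pi_0(a)$ sends $[x]_\ell$ to $c_\ell[\varphi x]_\ell$,
with $c_\ell\in\Q_\ell^\times$ independent of $x$.

Now $[x]_\ell$ is divisible by $\ell^n$ if and only if $x$ is an $\ell^n$-th power.
Our normalization shows that $c_\ell$ is a unit, and then that $\varphi$ preserves divisibility by $\ell$.
As $\ell$ is arbitrary, $\varphi$ restricts to an isomorphism $K^\times/k^\times\to K'^\times/k'^\times$.

\emph{Step 3: the field.}
By \cite[Thm.~4]{CP} (see also \cite{BT}), in dimension at least two,
an isomorphism $K^\times/k^\times\to K'^\times/k'^\times$ which preserves algebraic dependence in both directions
is induced, up to inversion, by an isomorphism of fields $\tau$.
After possibly changing the sign of $\lambda$, we have $\alpha[x]=\lambda[\tau x]$.

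Apply this to each finite Galois extension $K_1/K$ and to the extension $K_1'/K'$ which corresponds to it under $a$.
By Lemma~\ref{lem:kummer-rigid}, the resulting isomorphisms $K_1\to K_1'$ are compatible with each other,
and they are equivariant with respect to $\pi_0(a)$.
They therefore have the same scalar $\lambda$, and their union is $\bar\tau$. \qed

\section{The specialization theorem}\label{sec:spec}
\subsection{The setting}\label{sec:setting}
\emph{In Sections 4 to 6, $K$ has dimension two,
and $a$ is an automorphism of $\Pi_K$ with $\pi_0(a)=\mathrm{id}$.}
By Lemma~\ref{lem:kummer-rigid}, the isomorphism $\bar\tau$ of Prop.~\ref{prop:field} is the identity.
Thus
\begin{equation}\label{eq:lambda}
\alpha[u]=\lambda[u]\qquad\text{for all }u\in\bar K^\times.
\end{equation}

Call a subfield $F\subset\bar K$ \emph{admissible} if it is a curve subfield of some finite extension of $K$.
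Finite extensions of admissible fields are admissible.
By \eqref{eq:lambda} and Lemma~\ref{lem:subcat},
$\alpha$ acts on $\cL(K_1)$ for every finite extension $K_1/K$, and on $\cL(F)$ for every admissible $F$.
These actions commute with pullback along inclusions of such fields.

\begin{thm}\label{thm:spec}
Let $D$ be a divisor of a finite extension $K_1$ of $K$.
There are an identification of $k(D)$ with an admissible field, and a monoidal isomorphism
\[
\mu_D\colon\alpha\circ\Psi_D\xrightarrow{\ \sim\ }\Psi_D\circ\alpha
\]
of functors $\cL(K_1)\to\cL(k(D))$.
In particular, $\alpha$ preserves the objects which are unramified along $D$.
\end{thm}

Choose a curve subfield $F\subset K_1$ for which $D$ is horizontal.
Then $\cK:=K_1\bar F$ is the function field of a smooth projective curve $\cC$ over $\bar F\subset\CC$.
Fix $P\in\cC(\bar F)$ over $D$; this identifies $k(D)$ with the admissible field $F(P)$.
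Let $\cL(\bar F)$ and $\cL(\cK)$ be the colimits of $\cL(F_1)$ and $\cL(K_1F_1)$ over the finite extensions $F_1/F$.
For $V\in\cL(\cK)$, put
\[
R(V):=\colim_SH^1(\cC\smallsetminus S,V),\qquad
H(V):=R(V^\vee)^\vee=\lim_SH^1_c(\cC\smallsetminus S,V),
\]
where $S$ runs through the sufficiently large finite subsets of $\cC(\bar F)$.
These spaces are representations of $\Pi_F^0(\Lambda)$, as are $p_*V$ and the $\Psi_Q(V)$ for $Q\in\cC(\bar F)$.
\emph{All natural transformations in this section are understood to be equivariant.}
We have an exact sequence
\begin{equation}\label{eq:boundary}
0\to p_*V\to\prod_Q\Psi_Q(V)\xrightarrow{\ \iota\ }H(V)\xrightarrow{\ \Delta\ }R(V).
\end{equation}
It is the limit of the sequences which relate the cohomology of $\cC\smallsetminus S$,
with and without compact supports, to that of the circles around the punctures.
The map $p_*V\to\Psi_Q(V)$ is injective for each $Q$.
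Hence so is each component $\iota_Q\colon\Psi_Q(V)\to H(V)$ of $\iota$.

Let $N=\ker(\Pi_{K_1}\to\Pi_F)$.
Then $p_*V=V^N$, and $R(V)=H^1(N,V)$ by Lemma~\ref{lem:good}.
Since $a$ preserves $N$, the functors $p_*$, $R$ and $H$ commute with $\alpha$.
Putting $\Psi'_Q:=\alpha^{-1}\Psi_Q\,\alpha$ and transporting \eqref{eq:boundary}, we get a second exact sequence
\begin{equation}\label{eq:boundary2}
0\to p_*V\to\prod_Q\Psi'_Q(V)\xrightarrow{\ \iota'\ }H(V)\xrightarrow{\ \Delta'\ }R(V).
\end{equation}
Our task is to compare the two.
The tool is the following formula, valid when $u\in\cK^\times$ is a unit at $Q$:
\begin{equation}\label{eq:twist}
\Psi_Q(V\otimes E_u)\simeq\Psi_Q(V)\otimes E_{u(Q)},\qquad
\Psi'_Q(V\otimes E_u)\simeq\Psi'_Q(V)\otimes E_{u(Q)}.
\end{equation}
These are isomorphisms of extensions.
The first is clear, and the second follows from it by \eqref{eq:lambda}.
In particular, the surjection $\Psi_P(V\otimes E_u)\to\Psi_P(V)$ splits when $u(P)=1$.

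\subsection{Two vanishing results}
\begin{lem}\label{lem:van1}
Every natural transformation $\xi\colon\Psi_P\to R$ is zero.
\end{lem}
\begin{proof}
Fix $V$.
After replacing $F$ by a finite extension, and $K_1$ accordingly,
we may assume that $V$, $P$ and $\xi_V$ are defined over $F$.
Put $W=V\otimes p^*\Psi_P(V)^\vee$, so that $\xi_V\in H^0(F,R(W))$.
Since $H^2(F,-)=0$, the Leray spectral sequence gives an exact sequence
\begin{equation}\label{eq:leray}
0\to H^1(F,p_*W)\to H^1(K_1,W)\to H^0(F,R(W))\to0.
\end{equation}
Lift $\xi_V$ to a class $c$.
Choose an elementary fibration $p\colon X\to B$ with function fields $K_1/F$,
such that $W$ and $c$ are defined on $X$, and $P$ lies outside $X$.

By the Lefschetz theorem, there is a smooth horizontal curve $Y_1\subset X$ such that $\pi_1(Y_1)\to\pi_1(X)$ is onto.
Choose further horizontal curves $Y_2,\dots,Y_r$, so that $\bigcup Y_i$ meets every fibre of $p$.
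By weak approximation, there is $u\in K_1^\times$ with $u(P)=1$ and with a simple zero along each $Y_i$.

By naturality and the splitting noted above, $\xi_V$ lifts to a section of $R(W\otimes E_u)$.
This section is defined over a finite extension of $F$, and by taking traces we may assume that it is defined over $F$.
Lift it to $H^1(K_1,W\otimes E_u)$, and let $c'\in H^1(K_1,W)$ be the image of the lift.
Then $c'$ maps to $\xi_V$, and $c'\cup[u]=0$.
By \eqref{eq:leray}, $c'-c$ comes from $F$, so $c'$ is defined outside finitely many fibres of $p$.
By \eqref{eq:res}, it vanishes at the generic point of each $Y_i$.

The residue of $c'$ along a fibre is a flat section of $W$ on that fibre.
Some $Y_i$ meets the fibre, and the residue of $c'|_{Y_i}$ at a point of the intersection
is a positive multiple of the value of this section.
So the section is zero, and $c'$ extends to $X$.
Since $H^1(X,W)\to H^1(Y_1,W)$ is injective, we get $c'=0$, and hence $\xi_V=0$.
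\end{proof}

\begin{lem}\label{lem:van2}
Let $Q\neq P$, and let $A$ be either $\Psi'_Q$ or $\Psi'_Q/p_*$.
Every natural transformation $\xi\colon\Psi_P\to A$ is zero.
\end{lem}
\begin{proof}
Fix $V$, and let $t\in\bar F^\times$.
Choose $u\in\cK^\times$ with $u(P)=1$ and $u(Q)=t$,
and with a simple zero at some point where $V$ is unramified.
The last condition ensures that $p_*(V\otimes E_u)$ is just $p_*$ of the subobject $V\subset V\otimes E_u$.
In both cases, \eqref{eq:twist} therefore shows that $A(V\otimes E_u)\to A(V)$ factors through $A(V)\otimes E_t$.

Since $\Psi_P(V\otimes E_u)\to\Psi_P(V)$ splits, $\xi_V$ lifts to $A(V)\otimes E_t$.
In other words, $\xi_V\cup[t]=0$.
This holds already over any finite extension of $F$ over which $\xi_V$ and $t$ are defined,
because restriction to a finite extension is injective on cohomology.
Taking for $t$ a uniformizer at a general point and applying \eqref{eq:res}, we get $\xi_V=0$.
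\end{proof}

\subsection{Proof of Thm.~\ref{thm:spec}}
\emph{Step 1: the isomorphism.}
By Lemma~\ref{lem:van1}, we have $\Delta'\circ\iota_P=0$.
So, by \eqref{eq:boundary2}, $\iota_P$ factors through a natural transformation
\[
\xi\colon\Psi_P\to\Bigl(\prod_Q\Psi'_Q\Bigr)\Big/p_*.
\]
Fix $Q_0\neq P$.
By Lemma~\ref{lem:van2}, the projection of $\xi$ to $\Psi'_{Q_0}/p_*$ vanishes.
Hence $\xi$ has a unique lift to $\prod_Q\Psi'_Q$ whose $Q_0$-component is zero.
This lift is natural and equivariant.
By Lemma~\ref{lem:van2} again, all its components with $Q\neq P$ vanish.
The remaining component is a natural transformation
\[
\mu\colon\Psi_P\to\Psi'_P\qquad\text{with}\qquad\iota'_P\circ\mu=\iota_P.
\]
It is injective because $\iota_P$ is.
The same argument applies to $a^{-1}$, so $\Psi_P(V)$ and $\Psi_P(\alpha V)$ have the same dimension,
and $\mu$ is an isomorphism.

Since $\iota'_P$ is injective, $\mu$ inherits two properties from $\iota_P$ and $\iota'_P$.
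First, for $V\in\cL(K_1)$ it is equivariant under all of $\Pi_{F(P)}$.
Second, for $T\in\cL(\bar F)$ it is given by $\mu\otimes\mathrm{id}_T$ on $\Psi_P(V\otimes p^*T)=\Psi_P(V)\otimes T$.

\emph{Step 2: tensor products.}
Let $V,W\in\cL(\cK)$ and $v\in\Psi_P(V)$.
Let $c\in R(V^\vee\otimes W^\vee)$, and choose a finite-dimensional subobject $T$ which contains $c$.
By \eqref{eq:leray}, the inclusion of $T$ comes from an extension
\[
0\to W^\vee\to E\to V\otimes p^*T\to0
\]
in $\cL(\cK)$.
The obstruction to lifting $v\otimes c$ to $\Psi_P(E)$ is the residue of $c$ at $P$, evaluated on $v$.
It lies in the local coinvariants of $W^\vee$, which are dual to $\Psi_P(W)$.
As $\iota_P$ is dual to the residue,
$v\otimes c$ lifts if and only if $c$ annihilates $\iota_P(v\otimes\Psi_PW)$.
In the same way, $\mu(v)\otimes c$ lifts to $\Psi'_P(E)$ if and only if $c$ annihilates $\iota'_P(\mu(v)\otimes\Psi'_PW)$.

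The two lifting problems correspond under $\mu$.
So these two finite-dimensional subspaces of $H(V\otimes W)$ have the same annihilator, and are equal.
This means that
\[
\mu(v\otimes\Psi_PW)=\mu(v)\otimes\Psi'_PW.
\]
Exchanging the roles of $V$ and $W$, we see that $\mu(v\otimes w)$ is a multiple of $\mu(v)\otimes\mu(w)$ for all $v$ and $w$.
An automorphism of a tensor product which preserves the line through each pure tensor is a scalar.
The scalar does not depend on $V$ and $W$, as one sees from $V\oplus\Lambda$ and $W\oplus\Lambda$.
After multiplying $\mu$ by it, $\mu$ becomes monoidal.
We take $\mu_D:=\alpha(\mu)$. \qed

\part{Paths and motives}

\section{From one surface to all varieties}\label{sec:paths}
We remain in the setting of Section~\ref{sec:setting},
and we fix the data of Theorem~\ref{thm:spec} for every divisor of every $K_1$.

A \emph{twist} of a local system $V$ on $X$ is a local system on $X$
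whose stalks at all points are identified with those of $V$.
Two twists are \emph{equal} if these identifications define an isomorphism of local systems between them.
Thus a twist is just a new rule for parallel transport between the stalks of $V$.
The aim of this section is the following result.

\begin{prop}\label{prop:paths}
To every variety $X$ and every $V\in\cL(X)$ one can attach a twist $V^\alpha$,
compatibly with morphisms of local systems, tensor products and pullbacks.
If $X$ is a model of a finite extension of $K$ or of an admissible field,
then $V^\alpha$ is naturally and monoidally isomorphic to $\alpha V$ at the generic point.
\end{prop}

We define the twists in stages.
A morphism $f$ between varieties on which they have been defined is called \emph{compatible}
if $f^*(V^\alpha)=(f^*V)^\alpha$ for all $V$.
Paths lift along finite surjective maps of curves,
so the equality of two twists on a curve may be checked after such a map.

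\subsection{Points of curves}
Let $F$ be an admissible field, and let $x$ be a point of its projective model.
Let $\gamma$ be a loop around $x$, so that $\Psi_x(V)=V^\gamma$.

\begin{lem}\label{lem:end-curve}
Let $e\geq1$, and let $\xi_V\colon V^\gamma\to V^{\gamma^e}$ be natural in $V\in\cL(F)$, with $\xi_\Lambda=\mathrm{id}$.
If $e=1$, or if $V$ is unramified at $x$, then $\xi_V$ is the identity.
\end{lem}
\begin{proof}
Let $v\in V^\gamma$, and let $\varphi$ be a linear form on the stalk of $V$ with $\varphi(v)=0$.
Choose an open curve on which $V$ is defined, and such that $\gamma$ is part of a free basis of its fundamental group.
Let $\gamma$ act on $E=V\oplus\Lambda$ by $(w,t)\mapsto(\gamma w,t+\varphi(w))$,
and let the other generators act diagonally.
Then $E$ is an extension of $V$ by $\Lambda$, so it lies in $\cL(F)$.

The vector $v$ lifts to $E^\gamma$, and so $\xi_V(v)$ lifts to $E^{\gamma^e}$.
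Under either hypothesis, this means that $\varphi(\xi_V(v))=0$.
Hence $\xi_V(v)$ is a multiple of $v$.
Applying this to $(v,1)\in V\oplus\Lambda$ gives $\xi_V(v)=v$.
\end{proof}

\begin{lem}\label{lem:theta}
There is a unique monoidal isomorphism $\theta_x\colon\Psi_x\to\Psi_x\circ\alpha$ on $\cL(F)$.
\end{lem}
\begin{proof}
Uniqueness follows from Lemma~\ref{lem:end-curve}.
Let $F$ be a curve subfield of $K_1$.
If $K_1$ has a divisor $D$ over $x$ with ramification index one,
then $\Psi_D(p^*V)$ is the constant local system with stalk $\Psi_x(V)$, and $\mu_D$ gives $\theta_x$.

In general, Abhyankar's lemma provides a finite Galois extension $F_1/F$ and a point $x_1$ over $x$,
such that $K_1F_1$ has a divisor over $x_1$ with ramification index one.
So $\theta_{x_1}$ exists.
The stabilizer of $x_1$ in $\Gal(F_1/F)$ acts on $\cL(F_1)$.
It commutes with $\Psi_{x_1}$, and also with $\alpha$, because $\alpha$ is the identity on finite local systems.
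By uniqueness it fixes $\theta_{x_1}$.
Passing to invariants gives $\theta_x$.
\end{proof}

Call a curve \emph{admissible} if its function field has been identified with an admissible field.
On such a curve we let $V^\alpha$ be $\alpha V$, with its stalks identified by the $\theta_x$.
Every curve can be made admissible.
Indeed, a general pencil gives a curve subfield $k(t)\subset K$,
which we may take algebraically independent of any two given admissible fields,
and every curve has a finite map to the line after compactification.

\subsection{Points of surfaces}
Let $X$ be a model of $K_1$ and $V\in\cL(X)$.
By Theorem~\ref{thm:spec} and purity, $\alpha V$ extends to a local system on $X$.
For a point $x$, let $E$ be the exceptional divisor of the blow-up of $x$.
Then $\Psi_E(V)$ and $\Psi_E(\alpha V)$ are constant,
and $\mu_E$ is an isomorphism $\theta_x\colon V_x\to(\alpha V)_x$.
This defines $V^\alpha$.
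To compare it with the twists on curves, we need an analogue of Lemma~\ref{lem:end-curve}.

\begin{lem}\label{lem:end-surface}
Let $y$ be a point of a smooth curve $E$ on a model of $K_1$.
Let $\cL_y\subset\cL(K_1)$ consist of the objects which are unramified near $y$ outside $E$,
and let $j$ be the inclusion of the complement of $E$.
Let $\xi$ be a natural endomorphism of the functor $V\mapsto(j_*V)_y$ on $\cL_y$, with $\xi_\Lambda=\mathrm{id}$.
If $V$ is unramified at $y$ and constant along $E$, then $\xi_V$ is the identity.
\end{lem}
\begin{proof}
A general pencil gives an elementary fibration $p\colon U\to B$ from a neighbourhood of $y$ to an affine curve,
such that $V$ is defined on $U$ and $E\cap U$ is finite \'etale over $B$.
Let $\varphi\in V_y^\vee$, and extend it to a section of $V^\vee$ on $E$.
As the fibres of $p$ are affine, the residue map
\[
R^1p_*(V^\vee|_{U\smallsetminus E})\to p_*(V^\vee|_{E\cap U})
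\]
is surjective.
Let $T$ be the preimage of the line $\Lambda\varphi$ (for $\varphi\ne0$), with its surjection $\epsilon\colon T\to\Lambda$.
Since $H^2(B,-)=0$, the inclusion of $T$ comes from an extension
$0\to\Lambda\to W\to V\otimes p^*T\to0$ on $U\smallsetminus E$,
whose residue along $E$ is $\varphi\otimes\epsilon$.

The object $W$ lies in $\cL_y$.
Under $W\to V\otimes p^*T\to V$, the image of $(j_*W)_y$ in $V_y$ is $\ker\varphi$.
So $\xi_V$ preserves every hyperplane, and is a scalar.
Replacing $V$ by $V\oplus\Lambda$ shows that the scalar is $1$.
\end{proof}

\begin{lem}\label{lem:compatible}
Let $X$ be a model of $K_1$. The following morphisms are compatible:
\begin{enumerate}[(i)]
\item the inclusion of a smooth closed curve $D\subset X$;
\item the blow-up $\tilde X\to X$ of a point;
\item a morphism $q\colon X\to C$ induced by the inclusion of an admissible field in $K_1$;
\item every morphism between admissible curves;
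\item every morphism from an admissible curve to $X$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $x\in D$. We show, more precisely, that
\begin{equation}\label{eq:corner}
\theta^X_x=\mu_D\circ\theta^D_x\qquad\text{on }\cL(X),
\end{equation}
where the superscript indicates the variety.
Blow up $x$, and let $y$ be the point where the exceptional divisor $E$ meets the strict transform of $D$.
By Theorem~\ref{thm:spec}, $\alpha$ preserves $\cL_y$.
On this category,
\[
\Psi_y\Psi_D(V)=(j_*V)_y=\Psi_y\Psi_E(V).
\]
So $\mu_D\circ\theta^D_y$ and $\mu_E\circ\theta^E_y$ are two natural isomorphisms $(j_*V)_y\to(j_*\alpha V)_y$.
By Lemma~\ref{lem:end-surface}, they agree when $V$ comes from $X$.
In that case the second one is $\theta^X_x$.

(ii) We have to compare the identifications of stalks at a point of $\tilde X$ and at its image.
Outside the exceptional divisor $E$ they agree by definition.
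On $E$, apply \eqref{eq:corner} to $E\subset\tilde X$.

(iii) Let $E$ be the exceptional divisor over a point $x$, and let $e$ be its ramification index over $q(x)$.
For a general point $y\in E$, we have $\Psi_y\Psi_E(q^*W)\simeq W^{\gamma^e}$, naturally in $W\in\cL(k(C))$.
So $\mu_E\circ\theta^E_y$ is a natural isomorphism $W^{\gamma^e}\to(\alpha W)^{\gamma^e}$.
Compose its inverse with $\theta_{q(x)}\colon W^\gamma\to(\alpha W)^\gamma$, and apply Lemma~\ref{lem:end-curve}.
This gives $\theta_x=\theta_{q(x)}$ on $\cL(C)$.

(iv) Constant maps are compatible, so let $f\colon C'\to C$ be non-constant.
Suppose first that $k(C)$ and $k(C')$ are algebraically independent in $\bar K$.
Choose $K_1$ containing both, and a model $X$ with a proper surjective map to $C\times C'$.
After blowing up, $X$ contains a smooth curve $D$ which is finite and surjective over the graph of $f$.
The maps $D\to C$ and $D\to C'$ are compatible by (i) and (iii), and hence so is $f$.
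In general, factor $f$ through a copy of $C'$ whose function field is independent of both.

(v) After blowing up $X$, a non-constant map factors through a smooth closed curve.
Now combine (i), (ii) and (iv).
\end{proof}

By (iv), the twist on a curve does not depend on how the curve is made admissible.

\subsection{Proof of Prop.~\ref{prop:paths}}
By the Lefschetz theorem, any finite number of paths between points of $X$
are homotopic to paths in a single curve mapping to $X$.
So there is at most one twist $V^\alpha$ for which all maps from curves to $X$ are compatible.
If it always exists, then it has all the required properties, since they can be checked on curves.

\emph{Surfaces.}
Let $X$ be any surface.
Embedding $k(X)$ in $\bar K$, we find a proper surjective map $f\colon X'\to X$ from a model of some $K_1$.
The two pullbacks of $(f^*V)^\alpha$ to the (possibly singular) scheme $X'\times_XX'$ have the same stalks.
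By Lemma~\ref{lem:compatible}(v), they are equal on every curve mapping to it, and hence they are equal.
By proper descent for local systems, $(f^*V)^\alpha$ descends to a twist $V^\alpha$ of $V$.
A map from a curve to $X$ lifts to $X'$ after a finite cover, so it is compatible.

\emph{Higher dimensions.}
Given a path between points of $X$, represent it by a path in a curve $C\to X$,
and use the parallel transport of $(V|_C)^\alpha$.
It is enough to show that two representatives $(C_1,\gamma_1)$ and $(C_2,\gamma_2)$ give the same result;
compatibility with composition then follows by using one curve for several paths.

We may assume that the $C_i$ are affine and, after passing to covers, that each $\gamma_i$ has distinct endpoints.
Glue $C_1$ and $C_2$ along the endpoints to a nodal curve $Z$,
and lift $Z\to X$ to a closed embedding in $X\times\A^n$.
Choose a normal crossings compactification of $X\times\A^n$
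in which the closure of $Z$ meets the boundary transversally, at smooth points.
By \cite{AK}, general hypersurfaces of high degree which contain this closure
cut out smooth subvarieties, down to dimension two.
They are transversal to the boundary strata:
along the closure of $Z$ by our choice, and elsewhere by Bertini's theorem.
By the Lefschetz theorem \cite[II.5]{GM}, we obtain a surface $S\supset Z$ with $\pi_1(S)\simeq\pi_1(X)$.
The paths $\gamma_1$ and $\gamma_2$ are homotopic in $S$, so the case of surfaces applies. \qed

\section{From paths to motives}\label{sec:motives}
The stalks of a motivic local system are Nori motives over $k$, so $\Gmot(k)(\Lambda)$ acts on each of them.

\begin{thm}\label{thm:motivic}
In the setting of Section~\ref{sec:setting}, there is $g\in\Gmot(k)(\Lambda)$ with the following property.
For every motivic local system $M$ on a model of $K$,
the action of $g$ on the stalks is an isomorphism of local systems $M^\alpha\to M$ over a dense open subset.
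\end{thm}

\subsection{Construction of $g$}
Let $\cP(X)$ be the fundamental groupoid of $X$ on the set of objects $X(k)$.
Let $\cG(X)$ be its motivic version:
$\cG(X)(x,y)$ is the affine $\Lambda$-scheme of tensor isomorphisms $x^*\to y^*$ on $\Geo(X)$.
Parallel transport in $V$ and in $V^\alpha$ gives two morphisms of groupoids
\[
\can,\ \beta\colon\cP(X)\to\cG(X)(\Lambda).
\]
Both are the identity on objects, and both are functorial in $X$, by Prop.~\ref{prop:paths}.
The image of $\can$ is Zariski dense.

Consider the differential graded algebra of regular cochains on $\cG=\cG(X)$,
\[
\Cmot^n(X):=\prod_{x_0,\dots,x_n}\mathcal O\bigl(\cG(x_0,x_1)\times\dots\times\cG(x_{n-1},x_n)\bigr).
\]
It computes the cohomology of $\pimot(X)$.
Let $\Ctop(X)$ be the cochain algebra of $\cP(X)$,
and $\Csing(X)$ the algebra of cochains on the singular simplices with vertices in $X(k)$.
We get two maps of presheaves of differential graded algebras
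\[
\can^*,\ \beta^*\colon\Cmot\to\Ctop\to\Csing.
\]
By Lemma~\ref{lem:good}, $\can^*$ is a quasi-isomorphism on every Artin neighbourhood.
It is therefore invertible in the derived category of \'etale sheaves on smooth $k$-varieties, and we put
\[
g:=\beta^*\circ(\can^*)^{-1}\colon\Csing\to\Csing.
\]

The complex $\Csing$ represents Betti cohomology on effective Voevodsky motives.
So $g$ is a natural endomorphism of Betti cohomology on these, compatible with shifts and K\"unneth maps.
It acts on $H^1(\mathbb G_m)$ by $\lambda\neq0$, by \eqref{eq:lambda}, and hence it extends to $\DA_{\mathrm{ct}}(k)$.
By the universal property in (M1), it defines an endomorphism of $\omega_k\otimes\Lambda$ on $\NM(k)$.
This endomorphism respects tensor products, since every motive is a subquotient of some $H^0(A)$.
By rigidity it is invertible, so $g\in\Gmot(k)(\Lambda)$.

\subsection{Proof of Thm.~\ref{thm:motivic}}
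We must show that
\begin{equation}\label{eq:flat}
g\circ\beta(\gamma)=\can(\gamma)\circ g\colon M_b\to M_{b'}
\end{equation}
for all paths $\gamma$ between points $b,b'$ of a suitable dense open set.
This property of $M$ passes to motivic subquotients and Tate twists,
and it may be checked after a finite extension of $K$.

\emph{Step 1: reduction to towers.}
Artin neighbourhoods over $\bar K$ form a basis of the site of smooth $\bar K$-varieties.
So effective motives over $\bar K$ are a localization of the derived category of presheaves on them,
and a constructible effective motive is a direct summand of a bounded complex $Z_\bullet$
of finite sums of Artin neighbourhoods.
The differentials of $Z_\bullet$ are $\Q$-linear combinations of morphisms.
Such a complex spreads out to a complex of towers over an Artin neighbourhood $B$ with $k(B)$ finite over $K$.
By (M1), we may therefore assume that $M$ is the relative cohomology of $Z_\bullet$ over $B$ in some degree $i$.
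Its stalk $M_b$ is the motive $H^i(Z_{\bullet,b})$.

\emph{Step 2: cochains on homotopy fibres.}
For a tower $f\colon Z\to B$ and a point $b$, put
\[
\Cmot^n(Z/b):=\prod_{z_0,\dots,z_n}
\mathcal O\bigl(\cG(Z)(z_0,z_1)\times\dots\times\cG(Z)(z_{n-1},z_n)\times\cG(B)(f(z_n),b)\bigr),
\]
and define $\Ctop(Z/b)$ in the same way from $\cP$.
For $\nu\in\{\can,\beta\}$, restriction to the fibre gives a commutative square, functorial in $Z$:
\[
\begin{array}{ccc}
\Cmot(Z/b)&\xrightarrow{\ \nu^*\ }&\Ctop(Z/b)\\
\big\downarrow&&\big\downarrow\\
\Cmot(Z_b)&\xrightarrow{\ \nu^*\ }&\Ctop(Z_b).
\end{array}
\]
Both vertical maps are quasi-isomorphisms.
On the right, this is Shapiro's lemma, since $Z$, $B$ and $Z_b$ are aspherical.
On the left, the upper complex computes $H^*(\pimot(Z),\mathcal O(\pimot(B)))$.
These groups are the stalks of the derived functors of $f_*$ on $\operatorname{Ind}\Geo(Z)$, evaluated on $\Lambda$.
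Lemma~\ref{lem:good} identifies them with $H^*(Z_b,\Lambda)$, and does the same for the lower complex.

Put $H_b:=H^i(\Tot\Cmot(Z_\bullet/b))$.
We obtain two maps $\can^*,\beta^*\colon H_b\to M_b$.
The first is an isomorphism, and $\beta^*\circ(\can^*)^{-1}$ is the action of $g$ on $M_b$.

\emph{Step 3: moving the base point.}
An element $\delta\in\cG(B)(b,b')(\Lambda)$ acts on the last factor in $\Cmot(Z/b)$,
and gives a map $\delta_*\colon H_b\to H_{b'}$.
Likewise, a path $\gamma$ acts on $\Ctop(Z/b)$, and induces the usual parallel transport in $M$.
Since $\nu$ is a morphism of groupoids,
\begin{equation}\label{eq:intertwine}
\nu^*\circ\nu(\gamma)_*=\can(\gamma)\circ\nu^*\qquad\text{for }\nu\in\{\can,\beta\}.
\end{equation}

The map $\delta_*$ depends algebraically on $\delta$.
Indeed, the cohomology does not change if the $z_j$ are restricted to non-empty finite sets of points,
chosen to be stable under the finitely many morphisms which occur in $Z_\bullet$,
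and then all the products are finite.
By density, \eqref{eq:intertwine} for $\nu=\can$ shows that
$\can^*$ identifies $\delta_*$ with the action of $\delta$ on $M$, for every $\delta$.
Now \eqref{eq:intertwine} for $\nu=\beta$ is exactly \eqref{eq:flat}. \qed

\begin{cor}\label{cor:surface}
If $\cL=\Geo$, then $a$ is conjugation by an element of $\Gmot(K)(\Lambda)$.
\end{cor}
\begin{proof}
By (M3), the theorem gives isomorphisms $\alpha M\to M$ in $\cL(K)$ for $M\in\NM(K)$.
They are natural and monoidal, since this can be checked on the stalks at general points.
Their stalks at $\eta$ form an element $h\in\Gmot(K)(\Lambda)$
with $h\,a^{-1}(\pi)=\pi\,h$ for all $\pi\in\Pi_K$.
\end{proof}

\section{Faithfulness}\label{sec:faithful}
In this section we prove the uniqueness part of the main theorem.

\begin{prop}\label{prop:faithful}
Let $K/k$ be a function field, and let $k\subseteq F\subsetneq K$ be algebraically closed in $K$.
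The kernel of $\Gmot(K)\to\Gmot(F)$ is $\pimot(K\bar F)$, formed over $\bar F$,
and its centralizer in $\Gmot(K)(\Lambda)$ is trivial.
\end{prop}

By a \emph{motivic sheaf} we mean an object in the heart of the ordinary $t$-structure on Nori motivic sheaves.
Say that $g\in\Gmot(k)(\Lambda)$ is \emph{continuous} on $X$
if, for every motivic sheaf on $X$, its action on the stalks is an endomorphism of the underlying sheaf.
The proof of the next lemma adapts the constructions of Nori in \cite{Nor}.

\begin{lem}\label{lem:continuous}
If $g$ is continuous on $\A^1$, then $g=1$.
\end{lem}
\begin{proof}
We claim that, if $g$ is trivial on the general stalks of a motivic sheaf $\cF$ on $\A^n$,
then it is trivial on $H^n(\A^n,\cF)$.
By Artin vanishing, we may assume that $\cF$ is the extension by zero of a local system
on the complement of a non-empty hypersurface $Y$, and that $g$ is trivial on all its stalks.

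Let $n=1$.
Let $\cF'$ be the kernel of the restriction of $\mathrm{pr}_1^*\cF$ to the diagonal of $\A^2$.
Since $H^0(\A^1,\cF)=0$, the complex $R\mathrm{pr}_{2*}\cF'$ is a single sheaf $\cH$ in degree one,
and there is an exact sequence of motivic sheaves
\[
0\to\cF\to\cH\to H^1(\A^1,\cF)\to0
\]
whose last term is constant.
As $R\mathrm{pr}_{1*}\cF'=0$, the sheaf $\cH$ has no non-zero global sections.
The endomorphism $g-1$ of $\cH$ kills $\cF$, so it factors through a map from a constant sheaf to $\cH$.
Hence it is zero, and $g$ is trivial on $H^1(\A^1,\cF)$.

For $n>1$, choose a linear projection $\pi\colon\A^n\to\A^{n-1}$ which is finite on $Y$.
By \cite[\S1]{Nor}, $R^q\pi_*\cF$ vanishes for $q\neq1$,
and the stalks of $R^1\pi_*\cF$ are the first cohomology groups of the fibres.
By the case $n=1$, $g$ is trivial on these stalks.
Since $H^n(\A^n,\cF)=H^{n-1}(\A^{n-1},R^1\pi_*\cF)$, the claim follows by induction.

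Every Nori motive is a subquotient of a sum of Tate twists of motives $H^n(X,X')$,
where $X$ is affine of dimension $n$, possibly singular, and $X'\subset X$ is closed \cite[\S9.2]{HMS}.
Pushing forward along a finite map $X\to\A^n$ puts these motives in the form treated by the claim.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:faithful}]
The description of the kernel follows from \eqref{eq:fund} and (M3).
Let $z$ centralize it.
The image of $z$ in $\Gal(\bar K/K)$ centralizes $\Gal(\bar K/K\bar F)$,
so it fixes the $\ell$-adic Kummer classes of $K\bar F$.
By Lemma~\ref{lem:kummer-rigid} it fixes $K\bar F$, and so $z\in\Gmot(K\bar F)(\Lambda)$.
Enlarging $F$ only shrinks the kernel.
We may thus assume that $F=k$, and that $K$ is the function field of a projective curve $C$.

The element $z$ acts on each $M\in\NM(K)$ by an automorphism $z_M$ of the underlying local system.
Let $g$ be the image of $z$ in $\Gmot(k)(\Lambda)$.
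Let $x$ be a point of $C$.
Choose an open subset $j\colon U\to C$ on which $M$ is defined, and which omits $x$ and at least one other point.
By (M2), $g$ acts on $H^1(U,M)$ as the map induced by $z_M$.
The residue map $H^1(U,M)\to(R^1j_*M)_x$ is a surjective morphism of motives,
so the same is true on $(R^1j_*M)_x$.
For the unit motive, this says that $g$ is trivial on $\Q(-1)$.
By duality, $g$ then acts on $(j_*M)_x$ as $z_M$, for every $M$ and every $x$.

A motivic sheaf $\cF$ on a curve is glued from a local system $j^*\cF$
along finitely many morphisms of motives $\cF_x\to(j_*j^*\cF)_x$.
It follows that $g$ is continuous on every open subset of $C$.
One of these has a finite map $t$ to $\A^1$.
Since $\cF$ embeds in $t_*t^*\cF$ for every $\cF$ on $\A^1$, the element $g$ is continuous on $\A^1$ as well.
By Lemma~\ref{lem:continuous}, $g=1$.
Hence all the $z_M$ are trivial, and $z=1$.
\end{proof}

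\section{Proofs of the main results}
We will use the following remark twice.
If an automorphism $b$ of a group is the identity on a normal subgroup with trivial centralizer,
then $b$ is the identity, because each $\pi^{-1}b(\pi)$ centralizes that subgroup.
We apply this to groups of $\Lambda$-points, which are schematically dense by (M4).

\subsection{Proof of Thm.~\ref{thm:main}}\label{sec:proof-main}
The isomorphism attached to $(\tau,h)$ acts on components by conjugation with an extension of $\tau$ to $\bar K$.
So it determines $\tau$, by Lemma~\ref{lem:kummer-rigid}.
It then determines $h$, by Prop.~\ref{prop:faithful} with $F=k$.

Now let $a$ be any isomorphism, and let $\bar\tau$ be given by Prop.~\ref{prop:field}.
By (M3) and (M4), there is a motivic path over $\bar\tau|_K$ which induces $\bar\tau$ on components.
Composing with the inverse of the associated isomorphism, we may assume that $K=K'$ and $\pi_0(a)=\mathrm{id}$.
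We must show that $a$ is conjugation by an element of $\Gmot(K)(\Lambda)$,
and we do so by induction on the dimension $d$ of $K$.

For $d=2$, this is Cor.~\ref{cor:surface}.
For $d>2$, choose a curve subfield $F\subset K$.
By Prop.~\ref{prop:field} and Lemma~\ref{lem:subcat}, $a$ preserves the kernel $N$ of $\Pi_K\to\Pi_F$.
This kernel is $\pimot(K\bar F)_\Lambda$, and $K\bar F$ has dimension $d-1$ over $\bar F$.
Its group of components embeds in that of $\Pi_K$.
By induction, $a|_N$ is conjugation by some $h\in\Gmot(K\bar F)(\Lambda)$.
By Prop.~\ref{prop:faithful} and the remark above, $a$ is conjugation by $h$. \qed

\begin{rmk}\label{rmk:curves}
Let $F$ have dimension one.
Then $H^2(\Pi_F,-)=0$, so the pro-unipotent radical of $\Pi_F$ is free.
Choose a Levi decomposition.
Any automorphism of the abelianized radical which commutes with the Levi factor
lifts to an automorphism of $\Pi_F$ which is trivial on that factor.
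Thus every linear automorphism of $H^1(F,\Lambda)$
is induced by an automorphism of $\Pi_F$ which is trivial on components.
Since $\Gmot(F)$ acts on Kummer classes by scalars, Theorem~\ref{thm:main} fails for $F$.
\end{rmk}

\subsection{Applications}\label{sec:proof-cor}
\begin{proof}[Proof of Thm.~\ref{thm:out}]
By (M4), there is a motivic path over every $\tau\in\Aut(K)$.
So Theorem~\ref{thm:main} gives an exact sequence
\[
1\to\Gmot(K)(\Lambda)\to\Aut\bigl(\pimot(K)_\Lambda\bigr)\to\Aut(K)\to1.
\]
Dividing by inner automorphisms and using \eqref{eq:fund} gives the first part.

For the second, let $K=\bar\Q(X)$, so that $\Aut(K)=\Gal(\bar\Q/\Q)$.
The group $\pimot(K)$ is also the kernel of $\Gmot(\Q(X))\to\Gmot(\Q)$.
Conjugation gives a homomorphism $\Gmot(\Q)(\Lambda)\to\Out(\pimot(K)_\Lambda)$.
Both groups are extensions of $\Gal(\bar\Q/\Q)$ by $\Gmot(\bar\Q)(\Lambda)$,
and the homomorphism is the identity on the subgroup and on the quotient.
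\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:geo}]
We take $\cL=\Loc$.
By (M4), $\alpha$ comes from an automorphism $a$ of $\Pi_K$.
If $\alpha$ is the identity on finite local systems,
we may change $a$ by an inner automorphism so that $\pi_0(a)=\mathrm{id}$.
By Theorem~\ref{thm:motivic}, $\alpha M\simeq M$ for every motivic local system $M$.
Hence $\alpha$ preserves the subquotients of such local systems.

Now let $k=\bar\Q$ and $\Lambda=\CC$.
Let $\tau\in\Aut(K)$ be given by Prop.~\ref{prop:field}, and extend $\tau|_{\bar\Q}$ to $s\in\Aut(\CC)$.
Transport regular singular connections along $(\tau,s)$.
By the Riemann--Hilbert correspondence, this is an $s$-semilinear tensor autoequivalence of $\Loc(K)$.
Composing with extension of coefficients along $s^{-1}$ gives a linear one, $\alpha_\tau$,
which acts on finite covers as $\tau$ does.
It takes the relative cohomology of a complex of smooth $K$-varieties to that of the conjugate complex,
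so it and its inverse preserve geometric origin.
The first case applies to $\alpha_\tau^{-1}\circ\alpha$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:nm}]
By (M4), the equivalence comes from an isomorphism $b\colon\Gmot(K)_\Lambda\to\Gmot(K')_\Lambda$.
By assumption, $b$ maps $\pimot(K)_\Lambda$ onto $\pimot(K')_\Lambda$.
By Theorem~\ref{thm:main}, it agrees on this subgroup with the isomorphism attached to a unique pair $(\tau,h)$.
By Prop.~\ref{prop:faithful}, the two isomorphisms agree everywhere.
Another choice of $b$ differs by an inner automorphism, which does not change $\tau$.
\end{proof}

\end{document}
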